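# The replica symmetric formula for random $k$-SAT up to the asymptotic condensation threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chatterjee et al. proved the replica symmetric formula for the number of solutions of random $k$-SAT below the Gibbs uniqueness threshold, a clause density of $(2+o_k(1))(\log k)/k$. For large $k$ we prove the formula up to density $2^k\log2-\frac32\log2-k^32^{-k/2}$. This is optimal apart from the last term. For every $k\ge3$ we prove it up to density $\max\{6/5,2^{k-3}\}$, which we show exceeds the uniqueness threshold.

## 1. Introduction

Let $\Phi$ be a formula on $n$ variables with $\mathrm{Po}(\alpha n)$ independent, uniformly random clauses, each on $k$ distinct variables. Let $Z(\Phi)$ be its number of satisfying assignments. Put $d=k\alpha$ and $K=k-1$.

For $a\in(0,1]$ and a law $\nu$ on $(0,1)$, let $A,B$ be independent copies of
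$$\prod_{i\le N}\Big(1-a\prod_{j\le K}\mu_{ij}\Big),\qquad N\sim\mathrm{Po}(d/2),$$
where the $\mu$'s are independent with law $\nu$. Let $T_a\nu$ be the law of $A/(A+B)$, and let
$$\mathfrak B_a(\nu)=\mathbb E\log(A+B)-\alpha K\,\mathbb E\log(1-a\mu_1\cdots\mu_k).$$
The replica symmetric prediction of Monasson and Zecchina [MZ] is the statement
$$\pi=\lim_{t\to\infty}T_1^t\delta_{1/2}\ \text{ exists, and }\ \tfrac1n\log Z(\Phi)\to\mathfrak B_1(\pi)\ \text{ in probability.}\tag{RS}$$
It is predicted to hold up to the condensation threshold, which is $2^k\log2-\frac32\log2+o_k(1)$ [KMRSZ].

### Previous results

- Chatterjee et al. [C+], building on Montanari and Shah [MS], proved (RS) for $d<d_{\rm uniq}(k)$, the Gibbs uniqueness threshold of the associated Galton–Watson tree. Here $d_{\rm uniq}(k)=(2+o_k(1))\log k$. Their explicit ranges end at $\alpha\approx0.448,\ 0.311,\ 0.253$ for $k=3,4,5$.
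- Chen, Lonkar, Wang, Yang and Yin [CLWYY] proved pairwise decorrelation and non-reconstruction, and gave counting algorithms, for $\alpha\le2^k/k^{C}$ with $C$ a constant. He, Li and Yang [HLY] gave a faster sampler for $\alpha\le2^k/k^{16}$ and large $k$.
- Coja-Oghlan, Müller and Ravelomanana [CMR] proved the positive-temperature Bethe formula for large $k$ and $\alpha\le2^k\log2-10k$, *assuming* decorrelation. They also showed that it fails at low temperature above $2^k\log2-\frac32\log2+o_k(1)$.
- The satisfiability threshold is now known to exist for every $k$ [Ca, O1]. The positive-temperature free energy and the ground-state energy are given by Mézard–Parisi variational formulas [P2, P3, O2]. These results do not determine where the infimum is replica symmetric.

### New results

Put $\varepsilon_k=k^32^{-k/2}$, and let $k_0$ be a sufficiently large absolute constant.

**Theorem 1.** *(RS) holds in each of the following regimes.*

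- **I.** $k\ge3$ *and* $0<\alpha\le\max\{6/5,\,2^{k-3}\}$.
- **II.** $k\ge k_0$ *and* $0<\alpha\le2^k\log2-\frac32\log2-\varepsilon_k$.

Regime II is sharp, by the following hard-constraint counterpart of the negative result in [CMR].

**Theorem 2.** *If $k\ge k_0$ and $2^k\log2-\frac32\log2+\varepsilon_k\le\alpha\le2^k\log2$, then $\pi$ exists and $\frac1n\log Z(\Phi)\le\mathfrak B_1(\pi)-4^{-k}$ with high probability (w.h.p.).*

Theorem 1 strictly extends the main theorem of [C+] for every $k$:

**Proposition 3.** *We have $d_{\rm uniq}(3)\le7/2<3\cdot\frac65$, and $d_{\rm uniq}(k)<k2^{k-3}$ for $k\ge4$.*

We do not locate the transition inside the window of width $2\varepsilon_k$. For small $k$, regime I does not reach the predicted condensation threshold.

### Method

The main step shows that a crude bound on the overlap of two samples forces exact replica symmetry. It uses a cavity identity for a symmetrised relative entropy, in which only one new clause appears. Conversely, a lower bound on the free energy gives the crude overlap bound by a first moment calculation. Alternating the two steps lets us increase $\alpha$ continuously from $0$. A moment bound on the marginals then transfers the result to hard constraints.

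Symmetrised entropy was used for tree reconstruction by Külske and Formentin [KF]. We also use pinning [M, CKPZ], a perturbation by short clauses in the spirit of [P1], the Aizenman–Sims–Starr scheme [ASS], the pair exponent of [AM], and planting [AC]. Playing overlap bounds against free energy bounds is an idea from Talagrand's work [T].

Throughout, $o(1)$ refers to $n\to\infty$. An $O(\cdot)$ or $\Omega(\cdot)$ term that displays its dependence on $k$ has an absolute implied constant.

## 2. Inequalities for one clause

A random variable $\mu\in[0,1]$ is *symmetric* if $\mu$ and $1-\mu$ have the same law. Let $\xi_q$ take the values $0,\frac12,1$ with probabilities $\frac q2,1-q,\frac q2$. If $\mu$ is symmetric and $\mathbb E(2\mu-1)^2\le q$, then expanding in powers of $2\mu-1$ gives
$$\mathbb E\mu^r\le M_r:=\tfrac q2+(1-q)2^{-r}=\mathbb E\xi_q^r\qquad(r\ge1).\tag{1}$$
If $\varphi(x)=\sum_{r\ge2}c_rx^r$ with $c_r\ge0$, and $X,Y\in[0,1]$ are independent, then
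$$\mathbb E\varphi(XY)\le\mathbb EY^2\cdot\mathbb E\varphi(X).\tag{2}$$
Note that $\mathbb E\xi_{1/8}^2=9/32$.

Let $Q$ be a product of $k-2$ independent copies of $\xi_q$. Define
$$\chi(x,y)=\frac{yx(1-x)}{1-yx},\qquad \Gamma_k(q)=\sup_{0<x<1}\tfrac12\mathbb E\big[\chi(x,Q)^2+\chi(1-x,Q)^2\big].$$
Since $0\le\chi\le1$, the function $\Gamma_k$ is continuous. Also define
$$D(x,y)=(x-y)\log\frac xy,\qquad S(x,y)=(x-y)\int_y^x\frac{dt}{t(1-t)}\ \ge\ 4(x-y)^2.$$

**Lemma 4.** *Let $\langle\cdot\rangle$ be the average under a probability measure on a finite set $\Omega$. Let $\mu:\Omega\to(0,1)$ be a random function with the same law as $1-\mu$, such that $\mathbb E(2\mu(\gamma)-1)^2\le q$ for every $\gamma$. For independent copies $\mu_1,\dots,\mu_K$, put $\psi=1-a\mu_1\cdots\mu_K$. Then for all $\gamma,\gamma'\in\Omega$,*
$$\mathbb E\frac{D(\psi(\gamma),\psi(\gamma'))}{\langle\psi\rangle}\le K^2\Gamma_k(q)\;\mathbb E\frac{S(\mu(\gamma),\mu(\gamma'))}{\langle\mu\rangle(1-\langle\mu\rangle)}.$$

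*Proof.* Write $P=\mu_1\cdots\mu_K$ and $\bar\mu=\langle\mu\rangle$. Unprimed and primed quantities are evaluated at $\gamma$ and $\gamma'$. The left side equals
$$\sum_{r\ge1,\ l\ge0}\frac{a^{r+l+1}}r\,\mathbb E\big[(P-P')(P^r-P'^r)\langle P\rangle^l\big].$$
All terms are nonnegative, so we may take $a=1$.

Write $\langle P\rangle^l$ as the average of $P(\gamma_1)\cdots P(\gamma_l)$ over independent $\gamma_i$. Fix the $\gamma_i$ and put $V=\prod_i\mu(\gamma_i)$. By independence the expectation is $u^K+v^K-y^K-z^K$, where
$$u=\mathbb EV\mu^{r+1},\quad v=\mathbb EV\mu'^{\,r+1},\quad y=\mathbb EV\mu\mu'^{\,r},\quad z=\mathbb EV\mu^r\mu'.$$
Hölder's inequality and (1) give $yz\le uv$ and $y,z\le\max(u,v)\le M_{r+l+1}$. Assume $u\ge v$ and rescale so that $u=1$. Then
$$\begin{aligned}1+v^K-y^K-z^K&=(1-y^K)(1-z^K)+v^K-(yz)^K\\&\le K^2(1-y)(1-z)+K(v-yz)\ \le\ K^2(1+v-y-z).\end{aligned}$$
Undoing the scaling, the expectation is at most
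$$K^2M_{r+l+1}^{K-1}\,\mathbb E\big[V(\mu-\mu')(\mu^r-\mu'^r)\big].$$

Average over the $\gamma_i$, use $M_j^{K-1}=\mathbb EQ^j$, and sum the series. This bounds the left side by
$$K^2\,\mathbb E\left[\frac{\mu-\mu'}{\bar\mu(1-\bar\mu)}\int_{\mu'}^{\mu}\chi(x,Q)\chi(\bar\mu,Q)\,\frac{dx}{x(1-x)}\right].$$
The symmetry $\mu\leftrightarrow1-\mu$ lets us replace $\chi(x,Q)\chi(\bar\mu,Q)$ by
$$\tfrac12\mathbb E_Q\big[\chi(x,Q)\chi(\bar\mu,Q)+\chi(1-x,Q)\chi(1-\bar\mu,Q)\big].$$
This is at most $\Gamma_k(q)$ by Cauchy–Schwarz. ∎

**From now on, $q=1/4$ if $k=3$, and $q=1/8$ if $k\ge4$.** Put $e_k=0.136\,(9/32)^{k-3}$. For the rest of this section, regime II may be enlarged to $\alpha\le2^k\log2$.

**Lemma 5.** *In both regimes,*
$$\kappa:=dK^2\Gamma_k(q)<1,\qquad de_k\le\tfrac12,\qquad \tfrac d2\big(1+\tfrac d2\big)\big(\tfrac q2\big)^{k-2}<1.\tag{3}$$

*Proof.* Let $k=3$ and $z=x(1-x)\le\frac14$. We have $\chi(x,1)=x$, $\chi(x,\frac12)=z/(2-x)$, and $(2-x)^{-2}+(1+x)^{-2}\le\frac54$. Hence
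$$\Gamma_3(\tfrac14)\le\max_{0\le z\le 1/4}\Big[\tfrac18\big(\tfrac12-z\big)+\tfrac{15}{32}z^2\Big]=\tfrac1{16}.$$
For $d\le3.6$, the three quantities in (3) are at most $0.9$, $0.49$ and $0.63$.

For $y<1$, calculus gives $\max_x\chi(x,y)=(1-\sqrt{1-y})/(1+\sqrt{1-y})$. The square of this maximum is below $0.03$ at $y=\frac12$ and below $0.0052$ at $y=\frac14$. Thus
$$\Gamma_4(\tfrac18)\le\tfrac1{512}+\tfrac7{64}(0.03)+\tfrac{49}{64}(0.0052)<0.0093.$$
By (2), $\Gamma_k(\frac18)\le0.0093\,(9/32)^{k-4}$ for $k\ge4$. So in regime II all three quantities in (3) tend to $0$ as $k\to\infty$.

In regime I it suffices to take $d=k2^{k-3}$. For $k=4,5,6$ we have $dK^2=72,\ 320,\ 1200$, which gives $\kappa<0.67,\ 0.84,\ 0.89$. After that, $dK^2$ grows by a factor of at most $3.36<32/9$ per step. The other two quantities equal $0.306$ and $20/256$ at $k=4$. They decrease in $k$, because $d$ grows by a factor of at most $5/2$ per step. ∎

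Write $h=\log(\mu/(1-\mu))$, so that $|2\mu-1|\le|h|/2$. Let $\mathcal P$ be the set of symmetric laws with $\mathbb Eh^2<\infty$ and $\mathbb E(2\mu-1)^2\le q$.

Let $Y_r=\mathbb E(X/(2-X))^2$, where $X$ is a product of $r-1$ independent copies of $\xi_{1/8}$. Direct evaluation and (2) give
$$Y_3<0.032,\qquad Y_4<0.0073,\qquad Y_{r+1}\le\tfrac9{32}Y_r.$$

**Lemma 6.** *For every $a\in(0,1]$, the map $T_a$ has a unique fixed point $\pi_a$ in $\mathcal P$, and $T_a^t\delta_{1/2}\to\pi_a$. Also $\mathfrak B_a(\pi_a)\to\mathfrak B_1(\pi_1)$ as $a\to1$. Under $\pi_a$ we have $v:=\mathbb Eh^2\le de_k$, and*
$$-\mathbb E\log(1-a\mu_1\cdots\mu_r)\le-\log(1-2^{-r})+\frac{rv}8\min\{Y_r,(\mathbb E\mu^2)^{r-1}\}.\tag{4}$$
*In regime II, $v=O(k2^{-k})$, and for $r\in\{k-1,k\}$ the last term of (4) is $O(k^28^{-k})$.*

*Proof.* Under $T_a\nu$, the variable $h$ is a sum of $\mathrm{Po}(d)$ independent copies of $\pm L$, with fair signs, where $L=-\log(1-a\mu_1\cdots\mu_K)$. Its second moment is $d\,\mathbb EL^2$.

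*Contraction.* Let $W_2$ be the quadratic Wasserstein distance between laws of $h$. Couple $\nu,\nu'\in\mathcal P$ optimally and symmetrically. Then $W_2(T_a\nu,T_a\nu')^2\le d\,\mathbb E(L-L')^2$.

Change the $K$ inputs of $L$ one at a time. We have $\partial L/\partial h_j=\chi(\mu_j,a\prod_{i\ne j}\mu_i)$, and $\chi(x,y)^2$ is a power series in $y$ with nonnegative coefficients. By Cauchy–Schwarz along the segment from $h_j$ to $h_j'$, by (1), and by symmetry, each change has second moment at most $\Gamma_k(q)\,\mathbb E(h-h')^2$. Hence
$$W_2(T_a\nu,T_a\nu')^2\le\kappa\,W_2(\nu,\nu')^2.$$

*An invariant set.* Let $\nu$ be symmetric with $\mathbb Eh^2\le\frac12$. Put $m_r=\mathbb E\mu^r$ and $b_r=\frac78 2^{-r}$. Then $0\le m_r-b_r\le\frac1{16}$ by (1) and Jensen's inequality, so
$$m_r^2\le b_r^2+(b_r+m_r)/16.$$

For $x>0$ we have $\log(2\cosh x)\le x+e^{-2x}\le x\coth x$. Multiplying by $2\tanh x$ and integrating gives $\log^2(2\cosh x)\le\log^22+x^2$. Therefore
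$$\mathbb E\log^2(1-\mu)=\mathbb E\big[h^2/4+\log^2(2\cosh(h/2))\big]\le\log^22+\tfrac14.$$
Expanding $\log^2(1-x)$ in powers of $x$, we obtain
$$\mathbb E\log^2(1-\mu_1\mu_2)\le\tfrac{49}{64}\log^2\tfrac43+\tfrac7{128}\log^22+\tfrac1{16}\big(\log^22+\tfrac14\big)<0.136.$$
By (2),
$$\mathbb EL^2\le0.136\,(\mathbb E\mu^2)^{k-3}\le e_k.\tag{5}$$

So $T_a$ preserves the complete set of symmetric laws with $\mathbb Eh^2\le\frac12$. This set lies in $\mathcal P$ and contains $\delta_{1/2}$. Existence, uniqueness, convergence and $v\le de_k$ follow.

*Continuity.* By dominated convergence,
$$W_2(\pi_a,\pi_1)\le \frac{W_2(T_a\pi_1,T_1\pi_1)}{1-\sqrt\kappa}\to0\qquad\text{and}\qquad\mathfrak B_a(\pi_1)\to\mathfrak B_1(\pi_1).$$
Both logarithms in $\mathfrak B_a$ are $1$-Lipschitz in each input $h$. Hence $\mathfrak B_a(\pi_a)\to\mathfrak B_1(\pi_1)$.

*Proof of (4).* We may put $a=1$ on the left side. For $x\in[0,1]$ and $y=(x/(2-x))^2$, symmetry and convexity give
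$$-\mathbb E\log\frac{1-x\mu}{1-x/2}=-\tfrac12\mathbb E\log\big(1-y(2\mu-1)^2\big)\le y\,\mathbb E\log\cosh\tfrac h2\le\frac{yv}8.$$
Replace $\mu_1,\dots,\mu_r$ by $\frac12$ one at a time. Bound the mean of $y$ either by (1) with parameter $\frac18$ or by $y\le x^2$. This gives (4).

In regime II, $v\le de_k=O(k(9/16)^k)$ and $\mathbb E\mu^2\le\frac14(1+v/4)$. Thus $(\mathbb E\mu^2)^k=O(4^{-k})$, and (5) gives the remaining claims. ∎

For a large absolute constant $C_0$, define
$$f(\alpha)=\log2+\alpha\log(1-2^{-k}),\qquad \Delta(\alpha)=\begin{cases}d^2e_kY_k/16&\text{in regime I},\\ C_0k^28^{-k}\alpha&\text{in regime II},\end{cases}$$
and put $s=f-\Delta$. By (4), under $\pi_a$,
$$\mathbb E\log(1-a\mu_1\cdots\mu_k)\ge s'(\alpha).\tag{6}$$

## 3. The soft model

Let $\Phi_n$ consist of $\Phi$ together with $\mathrm{Po}(n^{1/10})$ random *short* clauses, of length $K$. Give an assignment the weight $e^{-\beta j}$ if it violates $j$ clauses. Let $Z_n$ be the total weight and $G$ the normalised measure. Put
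$$F_n(\alpha,\beta)=\tfrac1n\mathbb E\log Z_n,\qquad a=1-e^{-\beta}.$$
We call a quantity *negligible* if it is $n^{-\omega(1)}$. We use three standard facts.

**Concentration.** One clause changes $\log Z_n$ by at most $\beta$. Fix $\theta<\frac12$ and $\epsilon>0$. By Azuma's inequality and Poisson tail bounds, $\mathbb P(|\log Z_n-nF_n|>\epsilon n)$ is negligible, uniformly for $\beta=O(n^\theta)$.

**Mecke's formula.** If $\mathcal C$ consists of $\mathrm{Po}(\lambda)$ independent clauses and $c'$ is a further independent clause, then $\mathbb E\sum_{c\in\mathcal C}g(c,\mathcal C)=\lambda\,\mathbb Eg(c',\mathcal C+c')$.

**Invariance.** Obtain $\Phi^-$ from $\Phi_{n+1}$ by deleting $x_{n+1}$ and all clauses that contain it. Obtain $\Phi^-_j$ from $\Phi^-$ by adding $j$ random short clauses. Uniformly for $0\le j\le\log^2n$ and bounded $g\ge0$,
$$\mathbb Eg(\Phi_j^-)\le(1+o(1))\,\mathbb Eg(\Phi_n)+n^{-\omega(1)}\|g\|_\infty.\tag{7}$$
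In particular, the two laws are at total variation distance $o(1)$.

To see (7), note that the clause counts of $\Phi^-$ are Poisson with means $\alpha(n-K)$ and $n^{1/10}+o(1)$. For $\lambda\ge n^{1/10}$, changing the mean of $\mathrm{Po}(\lambda)$ by $O(1)$ and shifting it by $j$ multiplies its mass function by $1+o(1)$ within distance $\lambda^{2/3}$ of $\lambda$. The remaining mass is negligible.

For $\sigma,\tau\in\{\pm1\}^n$, let $R=\frac1n\sum_i\sigma_i\tau_i$ be their overlap. Let $\alpha_1$ be the largest density of the regime under consideration in Theorem 1. The next result is proved in Section 6, independently of Sections 4 and 5.

**Proposition 7.** *There are $\eta>0$ and $\beta_0\ge1$ such that, for every $\alpha\in[0,\alpha_1]$ and uniformly in $\beta\ge\beta_0$, the following event has negligible probability:*
$$\log Z_n\ge n(s(\alpha)-\eta)\quad\text{and}\quad G^{\otimes2}(R>q)>e^{-\eta n}.$$

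## 4. Replica symmetry at fixed temperature

**Proposition 8.** *Fix $\alpha\in(0,\alpha_1]$ and $\beta\ge\beta_0$. If $\liminf_n F_n>s(\alpha)-\eta$, then*
$$F_n\to\mathfrak B_a(\pi_a),\qquad \partial_\alpha F_n\to\mathbb E_{\pi_a}\log(1-a\mu_1\cdots\mu_k).$$

*Proof.* By concentration and Proposition 7, $G^{\otimes2}(R>q)\le e^{-\eta n}$ w.h.p.

**Step 1: states.** Choose $r$ uniformly from $\{0,\dots,\lceil\log n\rceil-1\}$, and choose $r$ independent uniform variables, which we call *pinned*. A *state* $\gamma$ is an assignment of the pinned variables. Let $\langle\cdot\rangle$ denote the average over independent states $\gamma,\gamma'$ with law induced by $G$.

For fixed $j$ and independent uniform indices $i_1,\dots,i_j$,
$$\mathbb E\Big\langle\Big\|G(\sigma_{i_1},\dots,\sigma_{i_j}\mid\gamma)-\bigotimes_{l\le j}G(\sigma_{i_l}\mid\gamma)\Big\|_{TV}\Big\rangle\to0.\tag{8}$$
Indeed, let $H_r\in[0,\log2]$ be the mean conditional entropy of a random variable of the formula given $r$ others. The mean relative entropy of the two laws in (8) is $\sum_{l=0}^{j-1}(H_r-H_{r+l})$. Its average over $r$ telescopes to $O(j^2/\log n)$. Pinsker's inequality gives (8).

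For a literal $\ell$, let $\bar\mu_\ell=G(\ell\text{ false})$ and $\mu_\ell(\gamma)=G(\ell\text{ false}\mid\gamma)$. If its variable is pinned, set $\mu_\ell\equiv\bar\mu_\ell$ instead. In both cases $\langle\mu_\ell\rangle=\bar\mu_\ell$ and $\mu_{\neg\ell}=1-\mu_\ell$.

W.h.p. all degrees are at most $\log n$, so every state has $G(\gamma)\ge e^{-O(\log^2n)}$. Computing the mean of $R$ under $G(\cdot\mid\gamma)^{\otimes2}$ shows that w.h.p.
$$\max_\gamma\ \frac1{2n}\sum_\ell(2\mu_\ell(\gamma)-1)^2\le q+o(1).\tag{9}$$
By (7), this also holds for $\Phi^-$.

**Step 2: the states agree.** For a uniform literal $\ell$, define
$$J_n=\mathbb E\frac{\langle S(\mu_\ell(\gamma),\mu_\ell(\gamma'))\rangle}{\bar\mu_\ell(1-\bar\mu_\ell)}.$$
We show that $J_{n+1}\le\kappa J_n+o(1)$.

All conditional log-odds of a variable are bounded by $\beta$ times its degree. So $J_n$ is bounded, and every integrand below is at most exponential in a degree and a number of new clauses. These counts are Poisson with bounded means. When they are bounded, the integrands are Lipschitz functions of the conditional laws involved. Thus errors that are $o(1)$ in probability are also $o(1)$ in expectation.

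By symmetry, compute $J_{n+1}$ at $\ell=\neg x_{n+1}$. W.h.p. $x_{n+1}$ is unpinned and lies in no short clause, and we can couple the pinned variables with those of $\Phi^-$. In this step, $G$, $\langle\cdot\rangle$ and $\mu$ now refer to $\Phi^-$.

Remove $\ell$ from the clauses that contain it, and remove $\neg\ell$ from the clauses that contain $\neg\ell$. This gives two families $\mathcal A,\mathcal B$ of $\mathrm{Po}(d/2)$ short clauses, independent of each other and of $\Phi^-$. Let $\hat A(\gamma),\hat B(\gamma)$ be the conditional means of their weights given $\gamma$.

In $\Phi_{n+1}$, the events $(\gamma,\ell\text{ false})$ and $(\gamma,\ell\text{ true})$ have probabilities proportional to $G(\gamma)\hat A(\gamma)$ and $G(\gamma)\hat B(\gamma)$. With $\hat h=\log(\hat A/\hat B)$, the integrand of $J_{n+1}$ is therefore
$$\frac{\langle(\hat A\hat B'-\hat A'\hat B)(\hat h-\hat h')\rangle}{\langle\hat A\rangle\langle\hat B\rangle}=2\frac{\langle\hat A\hat h\rangle}{\langle\hat A\rangle}-2\frac{\langle\hat B\hat h\rangle}{\langle\hat B\rangle}.$$

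For a clause $c$, let $\psi_c(\gamma)=1-a\prod_{\ell'\in c}\mu_{\ell'}(\gamma)$. By (8), we may replace $\hat A,\hat B$ by $A=\prod_{c\in\mathcal A}\psi_c$ and $B=\prod_{c\in\mathcal B}\psi_c$. Let $\langle\cdot\rangle_A$ be the average over independent states with weights proportional to $G(\gamma)A(\gamma)$. Let $\psi=\psi_c$ for a fresh short clause $c$. The symmetry between $\mathcal A$ and $\mathcal B$, followed by Mecke's formula, gives
$$\begin{aligned}J_{n+1}&=4\,\mathbb E\langle\log A-\log B\rangle_A+o(1)\\&=2d\,\mathbb E\left[\frac{\langle\psi\log\psi\rangle_A}{\langle\psi\rangle_A}-\langle\log\psi\rangle_A\right]+o(1)\\&=d\,\mathbb E\frac{\langle D(\psi(\gamma),\psi(\gamma'))\rangle_A}{\langle\psi\rangle_A}+o(1).\end{aligned}$$

At a cost of $o(1)$, take the literals of $c$ to be independent. By (9), Lemma 4 applies to $\langle\cdot\rangle_A$ with parameter $q+o(1)$. For a uniform literal $\ell$ of $\Phi^-$ it yields
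$$J_{n+1}\le(\kappa+o(1))\,\mathbb E\frac{\langle S(\mu_\ell(\gamma),\mu_\ell(\gamma'))\rangle_A}{\langle\mu_\ell\rangle_A(1-\langle\mu_\ell\rangle_A)}+o(1).\tag{10}$$

Now consider the formula $\Phi^-+\mathcal A$. Apply (8) jointly to $\ell$ and the variables of $\mathcal A$. It shows that the state weights of $\Phi^-+\mathcal A$ are within $o(1)$ of those of $\langle\cdot\rangle_A$. It also shows that the conditional marginals of $\ell$ in this formula are within $o(1)$ of $\mu_\ell(\gamma)$, on average over $\gamma$.

So the expectation in (10) is, up to $o(1)$, the functional $J$ of $\Phi^-+\mathcal A$. By (7), this is $J_n+o(1)$. Hence $J_{n+1}\le\kappa J_n+o(1)$, and $J_n\to0$.

Since $S(x,y)\ge4(x-y)^2$, we get $\mathbb E\langle(\mu_\ell-\bar\mu_\ell)^2\rangle\to0$. Together with (8), this gives, for every fixed $j$ and for both $\Phi_n$ and $\Phi^-$,
$$\mathbb E\Big\|G(\sigma_{i_1},\dots,\sigma_{i_j})-\bigotimes_{l\le j}G(\sigma_{i_l})\Big\|_{TV}\to0.\tag{11}$$

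**Step 3: the marginals.** Let $\nu_n$ and $\nu^-$ be the empirical laws of $(\bar\mu_\ell)_\ell$ in $\Phi_n$ and $\Phi^-$. Take a subsequence along which $\nu_n$, and hence $\nu^-$, converges in distribution to a random law $\nu$ on $[0,1]$.

By (11), restoring $x_{n+1}$ changes the marginal of a random old variable by $o(1)$. So $\nu_{n+1}-\nu^-\to0$ weakly in probability. Also by (11), the marginal of $x_{n+1}$ is within $o(1)$ of a random variable whose conditional law given $\Phi^-$ is $T_a\nu^-$.

For continuous test functions $g_1,g_2$, exchangeability gives
$$\mathbb E\big[g_1(\nu_{n+1})\,g_2(\bar\mu_{x_{n+1}})\big]=\mathbb E\Big[g_1(\nu_{n+1})\int g_2\,d\nu_{n+1}\Big].$$
Since $a<1$, the map $T_a$ is weakly continuous on laws on $[0,1]$. In the limit,
$$\mathbb E\Big[g_1(\nu)\int g_2\,d(T_a\nu-\nu)\Big]=0.$$
Thus $T_a\nu=\nu$ almost surely. This implies $\mathbb E_\nu h^2\le d\beta^2$, and then (9) gives $\nu\in\mathcal P$. By Lemma 6, $\nu=\pi_a$. Hence $\nu_n\to\pi_a$ in probability.

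**Step 4: the free energy.** The derivative $\partial_\alpha F_n$ is the mean change in $\log Z_n$ when one random $k$-clause is added. By (11) and Step 3, it has the stated limit.

With an error probability of $o(1)$, the formula $\Phi_n$ arises from $\Phi^-$ by adding $\mathrm{Po}(\alpha K)$ clauses of length $k$. Let $Z^-$ be the partition function of $\Phi^-$. Then (11) and Step 3 give
$$\mathbb E\log Z_{n+1}-\mathbb E\log Z^-\to\mathbb E_{\pi_a}\log(A+B),$$
$$\mathbb E\log Z_n-\mathbb E\log Z^-\to\alpha K\,\mathbb E_{\pi_a}\log(1-a\mu_1\cdots\mu_k).$$
Subtracting and taking Cesàro means gives $F_n\to\mathfrak B_a(\pi_a)$. ∎

**Corollary 9.** *For all $\alpha\in(0,\alpha_1]$ and $\beta\ge\beta_0$, we have $F_n\to\mathfrak B_a(\pi_a)\ge s(\alpha)$.*

*Proof.* Fix $\beta$, and call $\alpha$ *good* if $\liminf_n F_n(\alpha,\beta)>s(\alpha)-\eta$. We have $F_n(0,\beta)\to\log2=s(0)$ and $|\partial_\alpha F_n|\le\beta$.

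Suppose that every point of $[0,\alpha)$ is good. Proposition 8, (6) and bounded convergence give $\lim_nF_n(\alpha,\beta)\ge s(\alpha)$. By the Lipschitz bound, a neighbourhood of $\alpha$ is good. Hence all of $[0,\alpha_1]$ is good, and both claims follow. ∎

## 5. Hard constraints: proof of Theorem 1

Fix $\alpha\in(0,\alpha_1]$ and let $N\sim\mathrm{Po}(d/2)$. By the last inequality in (3), we can choose $q'>q$ and $p\in(2,3)$ such that
$$\rho^p:=\mathbb EN^p\,(q'/2)^{k-2}<1.$$
Fix $\theta\in(1/p,1/2)$. Put $X_\ell=-\log G(\ell\text{ true})$, and let $z_n=(\mathbb EX_\ell^p)^{1/p}$ for a uniform literal $\ell$. Constants in this section do not depend on $n$ or $\beta$.

**Lemma 10.** *There is a constant $C$ such that, for large $n$, if $\beta\in[\beta_0,n^\theta]$ and $F_n(\alpha,\beta)\ge s(\alpha)-\eta/2$, then $z_n\le C$.*

*Proof.* Let $n-\log^2n\le n'<n$. Since $|nF_n-n'F_{n'}|=O(\beta\log^2n)$, we have $F_{n'}\ge s(\alpha)-2\eta/3$. By concentration and Proposition 7, outside a negligible event the mean overlap in $\Phi_{n'}$ is at most $q+o(1)$.

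The mean overlap is the average squared magnetisation, and $X_\ell>t_0$ forces a magnetisation of absolute value above $1-2e^{-t_0}$. So, for a large constant $t_0$, at most a fraction $q'/2$ of the literals have $X_\ell>t_0$.

Consider $x=x_{n'+1}$ in $\Phi_{n'+1}$. The literal $\neg x$ lies in $N$ long clauses and $N'$ short clauses, where $N'$ is Poisson with mean $O(n^{-9/10})$. Remove $\neg x$ from these clauses and insert them into $\Phi^-$ one at a time, starting with the long ones. Let $L_i\in[0,\beta]$ be the decrease in the log partition function at the $i$th insertion. Then
$$X_x\le\log2+\sum_{i\le N+N'}L_i.$$
The event $\{N>\log^2n'\}\cup\{N'\ge2\}$ contributes $O(\beta^pn^{-9/5})=o(1)$ to $\mathbb EX_x^p$.

Each $L_i$ is at most $X_\ell$, computed just before the insertion, for every literal $\ell$ of the inserted clause. For a clause with literals $\ell_1,\dots,\ell_K$, this gives
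$$L_i^p\le t_0^p+X_{\ell_1}^p\prod_{j=2}^K\mathbf 1\{X_{\ell_j}>t_0\}.$$
Condition on $N\le\log^2n'$ and $N'\le1$. By (7), for $i\le N$,
$$\mathbb EL_i^p\le O(1)+(1+o(1))(q'/2)^{k-2}z_{n'}^p.$$
The case $N'=1$ has probability $o(1)$. In that case the last clause still has a literal, because $k\ge3$, so (7) gives $\mathbb EL_{N+1}^p\le(1+o(1))z_{n'}^p+o(1)$.

Minkowski's inequality now yields
$$z_{n'+1}\le O(1)+(\rho+o(1))z_{n'}.$$
Iterating this from the trivial bound $z_{n'}=O(\beta)$ proves the lemma. ∎

Let $U$ be the $G$-probability that a fresh clause is violated, and let $\ell$ be its first literal. After the clause is inserted, it is violated with probability
$$\frac{e^{-\beta}U}{1-U+e^{-\beta}U}\le\min\{1,e^{X_\ell-\beta}\}\le e^{-\beta/2}+\mathbf 1\{X_\ell>\beta/2\}.$$
Under the hypotheses of Lemma 10, Mecke's formula and Markov's inequality therefore give
$$-\partial_\beta F_n=\tfrac1n\,\mathbb E\big[\text{$G$-mean number of violated clauses}\big]\le C'\beta^{-p}.\tag{12}$$

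Take a constant $\beta_1\ge\beta_0$ with $C'\beta_1^{1-p}<\eta/8$. By Corollary 9, $F_n(\alpha,\beta_1)\ge s(\alpha)-\eta/4$ for large $n$. By (12), $F_n$ cannot fall to $s(\alpha)-\eta/2$ as $\beta$ increases from $\beta_1$ to $n^\theta$. So (12) holds on this whole interval, and
$$F_n(\alpha,n^\theta)\ge F_n(\alpha,\beta_1)-C'\beta_1^{1-p}.$$

At $\beta=n^\theta$, the expected number of violated clauses is $O(n^{1-p\theta})=o(1)$. Hence $Z(\Phi)\ge\frac12Z_n(n^\theta)$ w.h.p. In the other direction, $Z(\Phi)\le e^{o(n)}Z_n(\beta_1)$ w.h.p., because there are $o(n)$ short clauses.

By concentration and Corollary 9, w.h.p.
$$\Big|\tfrac1n\log Z(\Phi)-\mathfrak B_a(\pi_a)\Big|\le C'\beta_1^{1-p}+o(1),\qquad a=1-e^{-\beta_1}.$$
Let $\beta_1\to\infty$ and apply Lemma 6. This proves Theorem 1, given Proposition 7. ∎

## 6. The overlap bound: proof of Proposition 7

Let $w(\sigma)$ be the weight of $\sigma$ at inverse temperature $\beta_0$, counting only the long clauses. It bounds the true weight from above for every $\beta\ge\beta_0$. Put $\lambda=e^{-\beta_0}$. Discarding a negligible event, condition on the number $m=\alpha n+O(n^{2/3})$ of long clauses.

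Let $H$ be the binary entropy function. Two assignments at Hamming distance $xn$ have overlap $R=1-2x$. They both violate a random clause with probability at most $2^{-k}(1-x)^k$. Hence
$$\mathbb E\sum_{\sigma,\tau\text{ with overlap }R}w(\sigma)w(\tau)\le\exp\Big(n\big[2f(\alpha)+g_\alpha(R)+O(\lambda)+o(1)\big]\Big),$$
where
$$g_\alpha(R)=H(x)-\log2+\alpha\log\Big(1+\frac{(1+R)^k-1}{(2^k-1)^2}\Big).$$

Suppose that
$$g_\alpha(R)<-2\Delta(\alpha)\tag{13}$$
on a compact set of pairs $(\alpha,R)$. Take $\lambda$ and $\eta$ small, apply Markov's inequality, and divide by $Z_n^2\ge e^{2n(s-\eta)}$. This shows that these overlaps have total $G^{\otimes2}$-mass at most $e^{-2\eta n}$, outside a negligible event.

### Regime I

We have $\log2-H(x)\ge R^2/2$. So it suffices to show, for $\alpha=\alpha_1$ and $R\in[q,1]$, that
$$\alpha\frac{(1+R)^k-1}{(2^k-1)^2}+2\Delta(\alpha)<\frac{R^2}2.$$
After division by $R^2$ the left side is convex in $R$, so we need only check the endpoints.

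At $R=q$ the bounds are as follows.

| $k$ | first term | $2\Delta$ | $q^2/2$ |
|---|---|---|---|
| $3$ | $<0.0234$ | $<0.0071$ | $0.03125$ |
| $4$ | $<0.00535$ | $<0.00224$ | $0.0078125$ |

For $k\ge4$, increasing $k$ by one multiplies the first term by less than $0.7$ and the second by at most $(5/2)^2(9/32)^2<1$. At $R=1$ the left side is below $6/35+0.0071<\frac12$. This completes regime I.

### Regime II

Here $\Delta=O(k^24^{-k})$, and we must treat $0\le x\le7/16$. Put $\delta=2^{-k/2}$. For $\alpha=2^k\log2-c$ with $0\le c\le2$,
$$f(\alpha)=2^{-k}\big(c-\tfrac12\log2+O(2^{-k})\big).\tag{14}$$

**(a) The range $\delta\le x\le7/16$, $0\le c\le2$.** We have
$$g_\alpha\le H(x)-\big(1-(1-x)^k\big)\log2+O(2^{-k}).$$

- For $x\le1/(10k)$, use $H(x)\le x(1+\frac k2\log2)$ and $1-(1-x)^k\ge0.95kx$.
- For $1/(10k)\le x\le k^{-1/2}$, use $H(x)\le H(k^{-1/2})$ and $(1-x)^k\le e^{-1/10}$.
- For $x\ge k^{-1/2}$, use $H(x)\le H(7/16)<\log2$ and $(1-x)^k\le e^{-\sqrt k}$.

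In each case $g_\alpha\le-\delta$ for large $k$, so (13) holds.

**(b) The range $x\le\delta$, $c=2$.** For some $b=k\log2-O(k^2\delta)$,
$$g_\alpha=-f(\alpha)+H(x)+\alpha\log\Big(1-\frac{1-(1-x)^k}{2^k-1}\Big)\le-f(\alpha)+x\log\frac ex-bx.$$
The right side is at most $-f(\alpha)+e^{-b}\le-2^{-k-1}$, by (14).

Since $g_\alpha(R)$ increases with $\alpha$ for $R\ge0$, parts (a) and (b) prove (13) for all $R\ge q$ and all $\alpha\le2^k\log2-2$.

**(c) The range $x\le\delta$, $\frac32\log2+\varepsilon_k\le c\le2$.** Let $W(\sigma)$ be the total $w$-weight of the Hamming ball of radius $\delta n$ about $\sigma$. A probability is at most its $\delta$th power, so
$$G^{\otimes2}(R\ge1-2\delta)\le Z_n^{-1-\delta}\sum_\sigma w(\sigma)W(\sigma)^\delta.\tag{15}$$

Fix $\sigma$. Let $\mathbb E^*$ denote expectation in the *planted* model, where the law of the $m$ clauses is tilted by $w(\sigma)$. The clauses remain independent. The mean of the sum in (15) is
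$$e^{n(f(\alpha)+O(\lambda)+o(1))}\,\mathbb E^*W(\sigma)^\delta.$$

Call a clause *critical for $i$* if its only true literal under $\sigma$ is on variable $i$. Let $u_i$ be the number of such clauses. If the number of clauses were $\mathrm{Po}(m)$, the $u_i$ would be independent $\mathrm{Po}(\Lambda)$ variables, with
$$\Lambda=\frac{km}{n(2^k-1+\lambda)}=k\log2+O(k2^{-k}).$$
Conditioning on exactly $m$ clauses costs a factor $O(\sqrt m)$.

Reveal which clauses are critical for which variables. Flip a set $I$ of at most $\delta n$ variables. A clause critical for $i\in I$ stays satisfied only if another of its variables lies in $I$. This has probability at most $K\delta$, independently for different clauses. So if $\lambda\le\delta$, the mean weight of such a clause is at most $y:=k\delta$. Summing over $I$, we get
$$\mathbb E^*[W(\sigma)\mid(u_i)_i]\le\prod_i(1+y^{u_i}).$$

For $u\sim\mathrm{Po}(\Lambda)$,
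$$\mathbb E(1+y^u)^\delta\le1+e^{-\Lambda}\big[2^\delta-1+\delta(e^{\Lambda y}-1)\big]=1+\delta2^{-k}\big(\log2+O(k^2\delta)\big).$$
By Jensen's inequality, the mean of the sum in (15) therefore has exponential rate at most
$$f(\alpha)+\delta2^{-k}\big(\log2+O(k^2\delta)\big)+O(\lambda).$$
On the other hand, (14) and $4^{-k}=\delta^22^{-k}$ give
$$(1+\delta)s(\alpha)\ge f(\alpha)+\delta2^{-k}\big(\log2+\varepsilon_k-O(k^2\delta)\big).$$

Since $\varepsilon_k=k^3\delta$, the second rate exceeds the first, uniformly in $c$, once $k$ is large and $\lambda$ is small. For small $\eta$, Markov's inequality then bounds (15) by $e^{-2\eta n}$ whenever $Z_n\ge e^{n(s-\eta)}$, outside a negligible event. Together with (a) and (b), this proves Proposition 7. ∎

## 7. Sharpness: proof of Theorem 2

Lemma 6 gives the existence of $\pi=\pi_1$.

**A lower bound on $\mathfrak B_1(\pi)$.** Put $P=\mu_1\cdots\mu_K$ and $L=-\log(1-P)$. Let $h=\sum_i\pm L_i$, with $\mathrm{Po}(d)$ terms and fair signs. Then
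$$\mathfrak B_1(\pi)=\log2+\mathbb E\log\cosh\tfrac h2-\tfrac d2\,\mathbb EL-\alpha K\,\mathbb E\log(1-\mu_1\cdots\mu_k).$$
By Jensen's inequality, the last term is at least $-\alpha K\log(1-2^{-k})$. By (4), $\mathbb EL\le-\log(1-2^{-K})+O(k^28^{-k})$.

After averaging over the signs, $\log\cosh(h/2)$ is even and convex in each $L_i$. So replacing $L_i$ by $P_i\le L_i$ can only decrease its mean. By (1) and $v=O(k2^{-k})$, we have $4^{-K}\le\mathbb EP^2=O(4^{-k})$ and $\mathbb EP^4=O(16^{-k})$. Using $\log\cosh x\ge x^2/2-x^4/12$, we obtain
$$\mathbb E\log\cosh\tfrac h2\ge\frac{d\,\mathbb EP^2}8-\frac{3(d\,\mathbb EP^2)^2+d\,\mathbb EP^4}{192}\ge\frac d8\,4^{-K}-O(k^24^{-k}).$$
Finally, $\frac184^{-K}+\frac12\log(1-2^{-K})=\log(1-2^{-k})+O(8^{-k})$. Hence
$$\mathfrak B_1(\pi)\ge f(\alpha)-O(k^34^{-k}).\tag{16}$$

**An upper bound on $Z(\Phi)$.** Condition on $m=\alpha n+O(n^{2/3})$, and use the planted model of Section 6 with $\lambda=0$. Put $\epsilon=\varepsilon_k/10$ and $V_0=\{i:u_i=0\}$. Let $N_1$ be the number of clauses whose true literals all lie on $V_0$.

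Call a solution $\sigma$ *typical* if
$$\big||V_0|-2^{-k}n\big|\le\epsilon2^{-k}n\qquad\text{and}\qquad N_1\le\epsilon2^{-k}n.$$
By the Poisson comparison and Chernoff's bound, the first condition fails with planted probability $\exp(-\Omega(\epsilon^22^{-k}n))$.

Suppose the first condition holds, and reveal the critical clauses. They do not count towards $N_1$. Each other clause counts independently, with probability at most
$$\frac1{2^k-k-1}\sum_{j\ge2}\binom kj2^{(1-k)j}=O(k^28^{-k}).$$
So the second condition fails with probability at most $\exp(-\epsilon2^{-k}n)$. By Markov's inequality, w.h.p. the number of atypical solutions of $\Phi$ is at most
$$\exp\big(n[f(\alpha)-\Omega(k^64^{-k})]\big).\tag{17}$$

Suppose that $\Phi$ has a typical solution. For each of the $N_1$ clauses, remove from $V_0$ the variable of one true literal. The remaining variables of $V_0$ can be flipped arbitrarily, so $Z(\Phi)\ge2^{(1-2\epsilon)2^{-k}n}$.

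But $Z(\Phi)\le e^{nf(\alpha)+o(n)}$ w.h.p., and (14) gives $f(\alpha)<(1-2\epsilon)2^{-k}\log2$. So w.h.p. every solution is atypical. Comparing (17) with (16) proves the theorem. ∎

## 8. Comparison with uniqueness: proof of Proposition 3

We use the bound $d_{\rm uniq}(k)\le\min_{z>0}z(1-e^{-z/2})^{1-k}$ from [MS], as stated in [C+]. For $k\ge4$, the choice $z=4$ gives $4(1-e^{-2})^{1-k}<k2^{k-3}$.

Let $k=3$ and $d=7/2$. Consider the Galton–Watson formula in which each variable has $\mathrm{Po}(d)$ child clauses, each clause has two child variables, and all signs are uniform. Gibbs uniqueness means that the largest effect on the root marginal of a feasible assignment to generation $t$ tends to $0$ in mean. The threshold $d_{\rm uniq}$ is the infimum of the values of $d$ at which this fails. Suppose that it holds at $d=7/2$.

Give the variables of generation $t$ independent priors with parameters in $[\frac13,\frac23]$. Let $\mu_t^-\le\mu_t^+$ be the extreme root marginals over all such choices, and put $g_t=\mathbb E(\mu_t^+-\mu_t^-)$. Thus $g_0=\frac13$.

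Each of these marginals is a mixture of marginals under feasible boundary assignments, so $g_t\to0$. The free marginal has law $T_1^t\delta_{1/2}$ and lies between $\mu_t^-$ and $\mu_t^+$. By sign symmetry, $(\mu_t^-,\mu_t^+)$ has the same law as $(1-\mu_t^+,1-\mu_t^-)$.

Let $(P^-,P^+)$ be the coordinatewise product of two independent copies of $(\mu_t^-,\mu_t^+)$. Then $\mu_{t+1}^+=A/(A+B)$, where the clauses of $A$ have factors $1-P^-$ and those of $B$ have factors $1-P^+$. The opposite choice gives $\mu_{t+1}^-$.

Switch each clause from its minimising to its maximising value at an independent uniform time. Let $X_u$ be the root marginal at time $u\in[0,1]$. By Mecke's formula,
$$g_{t+1}=\frac d2\int_0^1\mathbb E\sum_{\zeta\in\{X_u,\,1-X_u\}}\frac{X_u(1-X_u)(P^+-P^-)}{(1-\zeta P^+)(1-\zeta P^-)}\,du,$$
where the sum has two terms and $(P^-,P^+)$ is independent of $X_u$.

By convexity, replacing both values of $\zeta$ by $\frac12$ gives a lower bound. Put $m_r^\pm=\mathbb E(\mu_t^\pm)^r$. Symmetry and convexity give $m_r^++m_r^-\ge2^{1-r}$ and $m_r^+-m_r^-\ge r2^{1-r}g_t$. Therefore
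$$\mathbb E\frac{P^+-P^-}{(1-P^+/2)(1-P^-/2)}=\sum_{r\ge1}2^{1-r}\big[(m_r^+)^2-(m_r^-)^2\big]\ge g_t\sum_{r\ge1}r8^{1-r}=\frac{64}{49}g_t.$$
In particular, $g_t>0$ for all $t$.

Since $\mu_{t+1}^-\le X_u\le\mu_{t+1}^+$, Lemma 6 shows that, uniformly in $u$ as $t\to\infty$,
$$\mathbb EX_u(1-X_u)\to\mathbb E_\pi\,\mu(1-\mu)\ge\tfrac14\big(1-\tfrac14de_3\big)>0.22.$$
For large $t$ we thus have $g_{t+1}\ge\frac72\cdot\frac{64}{49}\cdot0.22\,g_t>g_t$. This contradicts $g_t\to0$. ∎
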